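# The continuous Sárközy problem and the exponent 7/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuca, Orponen and Sahlsten proved that a compact planar set containing no pair $\{p,\,p+(z,z^2)\}$ with $z\ne0$ has Hausdorff dimension at most $2-\epsilon$, for a small unspecified $\epsilon>0$. They conjectured that the sharp bound is $3/2$. We disprove this and show that the sharp bound lies between $1.75$ and $1.7502$. If both $(z,z^2)$ and $(z,2z^2)$ are forbidden, the sharp bound is exactly $7/4$. The results extend to every smooth hypersurface through the origin of $\mathbb R^d$ with definite second fundamental form. For $d\geq5$ we determine the threshold exactly: it is $d-1$.

## 1. Introduction

Say that $K\subset\mathbb R^d$ *avoids* $E\subset\mathbb R^d$ if $(K-K)\cap E\subset\{0\}$. Write $\dim$ for Hausdorff dimension. The continuous Sárközy problem asks how large $\dim K$ can be if $K\subset\mathbb R^2$ avoids the parabola $\{(z,z^2):z\in\mathbb R\}$.

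### Previous results

Kuca, Orponen and Sahlsten [KOS] proved that $\dim K\le2-\epsilon$ for a small constant $\epsilon>0$, which they did not compute. They observed that suitable $\frac12$-Hölder graphs are examples of dimension $3/2$, and conjectured that $3/2$ is the threshold. They also asked whether $\dim_\Pi K>2$ forces the pattern. Here $\dim_\Pi$ is Hausdorff dimension in the parabolic metric $\max\{|x-x'|,|y-y'|^{1/2}\}$.

The exponent $3/2$ does suffice for the analogous problem over finite fields [KOS]. It also suffices for the set $\{y-y'-(x-x')^2:(x,y),(x',y')\in K\}$ to have nonempty interior [GIT].

Bruce and Pramanik [BP] extended the bound $d-\epsilon$ to all curves of finite type in $\mathbb R^d$, again with a small non-optimal $\epsilon$. To my knowledge, $3/2$ and $2-\epsilon$ were the best bounds for the parabola.

### New results

**Theorem 1.**

(a) There is a compact set $K\subset\mathbb R^2$ with $\dim K=7/4$ such that $K-K$ contains no point $(z,z^2)$ or $(z,2z^2)$ with $z\neq0$.

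(b) If $K\subset\mathbb R^2$ is Borel and $\dim K>1.7502$, then $(z,z^2)\in K-K$ for some $z\ne0$.

(c) If $K\subset\mathbb R^2$ is Borel and $\dim K>7/4$, then $(z,z^2)\in K-K$ or $(z,2z^2)\in K-K$ for some $z\ne0$.

This is a special case of the next theorem. Call $S\subset\mathbb R^d$ *elliptic* if $0\in S$ and, near $0$, the set $S$ is a smooth hypersurface without boundary whose second fundamental form is definite. Paraboloids and spheres through $0$ are examples. Put
$$
s_d=\max\Big\{\frac{3d+1}{4},\ d-1\Big\},\qquad
\varepsilon_2=\varepsilon_4=0.0002,\quad \varepsilon_3=0.0003,\quad \varepsilon_d=0\ \ (d\ge5).
$$

**Theorem 2.** Let $d\geq 2$, let $S\subset\mathbb R^d$ be elliptic, and let $\frac12S=\{p/2:p\in S\}$.

(a) Some compact set of dimension $s_d$ avoids $S\cup\frac12S$.

(b) Every Borel set avoiding $S$ has dimension at most $s_d+\varepsilon_d$.

(c) Every Borel set avoiding $S\cup\frac12S$ has dimension at most $s_d$.

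Thus the threshold for $S\cup\frac12S$ is determined exactly in every dimension, and so is the threshold for $S$ when $d\ge5$. For $S$ alone and $d=2,3,4$, the gap $\varepsilon_d$ remains open. Section 5 explains where it comes from.

We also answer the question about parabolic dimension, negatively, and obtain a nearly sharp density theorem.

**Theorem 3.**

(a) The supremum of $\dim_\Pi K$ over compact planar sets avoiding the parabola lies in $[2.5,\ 2.5004]$.

(b) For $0<\delta<1$, let $\mathfrak m(\delta)$ be the supremum of the areas of measurable sets $A\subset[0,1]^2$ such that $A-A$ contains no $(z,z^2)$ with $|z|\ge\delta$. Then, for every $\epsilon>0$,
$$
c_\epsilon\,\delta^{1/2+\epsilon}\le\mathfrak m(\delta)\le C\,\delta^{0.4996}.
$$

### Methods and credit

The arithmetic input to the construction is due to Pohoata [P], who used it to solve the minimal distance problem, building on [HPVZ]. In a totally real number field, elements of trace zero never differ by a nonzero square, and the norm turns this into quantitative separation.

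We use these sets as digits of a Cantor set with parabolic scaling. A plain digit construction loses Euclidean dimension because its horizontal projection is small. We recover the loss by translating each horizontal digit by an amount that depends on the preceding vertical digit. The dimension count is then of Bedford–McMullen type.

For the upper bounds we replace the spectral gap argument of [KOS] by a positivity argument in the spirit of Delsarte [D] and Kamae–Mendès France [KM]. We put the singular weight $|z|^{-2\beta}\,dz$ on the paraboloid in $\mathbb R^{n+1}$. Its Fourier transform has a positive contribution from the singularity and an oscillating contribution from the stationary point. At $\beta=n/4$ the two have the same order and the same leading amplitude, and this is exactly the exponent that matches the construction. A very small increase of $\beta$ makes the real part positive everywhere when $n\le 3$.

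**Notation.** Throughout, $d=n+1$ and points are written $(x,y)\in\mathbb R^n\times\mathbb R$. After an invertible linear change of variables, we may assume that near $0$ the set $S$ is the graph of a smooth function $|z|^2+O(|z|^3)$. Then $\frac12S$ is, near $0$, the graph of a smooth function $2|z|^2+O(|z|^3)$.

## 2. The construction

If $d\ge5$, a small disc in the hyperplane $y=0$ avoids $S\cup\frac12S$ and has dimension $d-1=s_d$. In the rest of this section, $n\le3$.

### 2.1. Arithmetic input

Let $F$ be a totally real number field of degree $k\ge3$. The degree can be arbitrarily large: take $F=\mathbb Q(\cos(2\pi/p))$ with $p$ a large prime. The following lemma is the construction of [P] in the form we need.

**Lemma 4.** There is $c=c(F,n)>0$ such that, for all large $N$, there are sets $A,B\subset[\frac14,\frac34]$ with the following properties.

1. $|A|\ge cN^{1/2}$ and $|B|\ge cN^{1-1/k}$.
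2. $A$ is $2N^{-1/2}$-separated and $B$ is $2N^{-1}$-separated.
3. For all distinct $a,a'\in A^n$, all $b,b'\in B$ and $\lambda\in\{1,2\}$,
$$
\big|\,b-b'-\lambda|a-a'|^2\,\big|\ge100/N .
$$

*Proof.* Let $\mathcal O$ be the ring of integers of $F$, and let $\sigma_1,\dots,\sigma_k$ be the real embeddings. Put $M=(\kappa N)^{1/(2k)}$, where $\kappa>0$ is a small constant. Define
$$
X=\{x\in\mathcal O:\max_i|\sigma_i(x)|\le M\},\qquad
Y=\{y\in\mathcal O:\operatorname{Tr}y=0,\ \max_i|\sigma_i(y)|\le M^2\},
$$
$$
A=\tfrac12+\tfrac1{4M}\,\sigma_1(X),\qquad B=\tfrac12+\tfrac1{16M^2}\,\sigma_1(Y).
$$
The map $(\sigma_1,\dots,\sigma_k)$ embeds $\mathcal O$ as a lattice of rank $k$, and its trace-zero part as a lattice of rank $k-1$. Hence $|X|\gtrsim_F M^k$ and $|Y|\gtrsim_F M^{2(k-1)}$. This gives property 1.

A nonzero $w\in\mathcal O$ has norm of absolute value at least $1$. So if all its conjugates have absolute value at most $L$, then $|\sigma_1(w)|\ge L^{1-k}$. Applied to differences, this shows that $A$ is $2^{-k-1}(\kappa N)^{-1/2}$-separated and $B$ is $2^{-k-3}(\kappa N)^{-1}$-separated.

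Now take distinct $x,x'\in X^n$ and any $y,y'\in Y$, and put
$$
w=y-y'-\lambda\sum_{l=1}^n(x_l-x_l')^2.
$$
Then $\operatorname{Tr}w=-\lambda\sum_{i,l}\sigma_i(x_l-x'_l)^2<0$, so $w\ne0$. All conjugates of $w$ have absolute value at most $10nM^2$. The quantity in property 3 therefore satisfies
$$
\frac{|\sigma_1(w)|}{16M^2}\ge\frac{(10n)^{1-k}}{16\kappa N}.
$$
Choosing $\kappa$ small in terms of $n$ and $k$ gives properties 2 and 3. ∎

### 2.2. A Cantor set with shifted digits

Let $N=T^2$, where $T$ is a large multiple of $10$. Define the digit sets
$$
U=\{\lfloor Na\rfloor:a\in A\}^n,\qquad
V=\{N\lfloor Nb\rfloor+10\ell:\ b\in B,\ \ell=0,\dots,N/10-1\}.
$$
With constants independent of $N$,
$$
|U|\gtrsim N^{n/2},\qquad |V|\gtrsim N^{2-1/k}. \tag{1}
$$
The set $V$ lies in $\{0,\dots,N^2-1\}$ and is $10$-separated.

Let $W=\{0,\dots,T-1\}^n$. Distinct numbers $\lfloor Na\rfloor$ differ by at least $T$. So $(u,w)\mapsto u+w$ is an injection of $U\times W$ into $\{0,\dots,N-1\}^n$.

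Since $2-1/k>n/2$, we have $|V|\ge|W|$ for large $N$. Fix a map $f:V\to W$ whose fibres all have at most $2|V|/|W|$ elements.

To a sequence $(u_j,v_j)_{j\ge1}$ in $U\times V$, associate the point
$$
\Big(\sum_{j\ge1}(u_j+w_j)N^{-j},\ \sum_{j\ge1}v_jN^{-2j}\Big),
\qquad\text{where } w_1=0,\quad w_j=f(v_{j-1})\ \ (j\geq2).
$$
Let $K_{F,N}\subset[0,1]^d$ be the compact set of all these points.

The first $m$ terms of the two sums give the lower corner of a closed box of size $(N^{-m})^n\times N^{-2m}$, which we call a *level-$m$ box*. The boxes of a given sequence are nested, and each contains the associated point.

**Lemma 5.** If $(x,y)$ and $(x',y')$ lie in different level-$m$ boxes, then for $\lambda\in\{1,2\}$,
$$
\big|\,y-y'-\lambda|x-x'|^2\,\big|>|x-x'|^2/N. \tag{2}
$$
In particular, (2) holds for any two distinct points of $K_{F,N}$.

*Proof.* Let $j\le m$ be the first index with $(u_j,v_j)\neq(u'_j,v'_j)$. The shifts $w_1,\dots,w_j$ are the same for both boxes. Put $z=N^{j-1}(x-x')$ and $h=N^{2(j-1)}(y-y')$. Then
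$$
|z|_\infty\le1,\qquad
\Big|z-\frac{u_j-u_j'}{N}\Big|_\infty\le\frac1N,\qquad
\Big|h-\frac{v_j-v'_j}{N^2}\Big|\le\frac1{N^2}.
$$
By homogeneity, it suffices to show that $|h-\lambda|z|^2|>|z|^2/N$.

Suppose that $u_j=u_j'$. Then $v_j\ne v'_j$, so $|h|\ge9N^{-2}$, while $|z|^2\le3N^{-2}$. Hence $|h-\lambda|z|^2|\ge3N^{-2}>|z|^2/N$.

Suppose that $u_j\ne u'_j$. Let $a\neq a'\in A^n$ and $b,b'\in B$ be the elements from which the $j$th digits arise. Then $|z-(a-a')|_\infty\le2/N$ and $|h-(b-b')|\le3/N$. Since $|a-a'|_\infty\le\frac12$ and $n\le3$, we get $\big||z|^2-|a-a'|^2\big|\le9/N$. Lemma 4 now gives
$$
|h-\lambda|z|^2|\ge(100-3-18)/N>3/N\ge|z|^2/N. \qquad ∎
$$

**Lemma 6.** $\displaystyle\liminf_{N\to\infty}\dim K_{F,N}\ge s_d-\frac1{2k}$.

*Proof.* Choose all $u_j$ and $v_j$ independently and uniformly. Let $\mu$ be the law of the associated point.

Prescribing the first $2m$ horizontal digits $u_j+w_j$ and the first $m$ vertical digits $v_j$ places the point in a closed grid cube of side $N^{-2m}$. Different prescriptions give different cubes.

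By the injectivity of $(u,w)\mapsto u+w$, such a prescription determines
$$
u_1,\dots,u_{2m},\qquad v_1,\dots,v_m,\qquad f(v_{m+1}),\dots,f(v_{2m-1}).
$$
Its probability is therefore at most $|U|^{-2m}|V|^{-m}(2/|W|)^{m-1}$.

A ball of radius $N^{-2m}$ meets a bounded number of the cubes. The mass distribution principle gives
$$
\dim K_{F,N}\ge\frac{\log\big(|U|^2|V||W|/2\big)}{2\log N}.
$$
By (1) and $|W|=N^{n/2}$, the lower limit of the right side is at least
$$
\frac12\Big(n+2-\frac1k+\frac n2\Big)=\frac{3d+1}{4}-\frac1{2k}. \qquad ∎
$$

### 2.3. Reaching the endpoint

Choose $r_0,C>0$ so that every $(z,h)\in S\cup\frac12S$ in the ball $B(0,r_0)$ satisfies
$$
|h|\le|z|\qquad\text{and}\qquad \big|h-\lambda|z|^2\big|\le C|z|^3\ \text{ for some }\lambda\in\{1,2\}. \tag{3}
$$
Translations and the maps $(x,y)\mapsto(rx,r^2y)$ preserve both (2) and Hausdorff dimension. By (2) and (3), any such copy of $K_{F,N}$ with diameter less than $\min\{r_0,1/(CN)\}$ avoids $S\cup\frac12S$.

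Put $h_i=4^{-i}r_0$ for $i\ge1$. By Lemma 6, we can choose a compact set $K_i\subset B((0,h_i),h_i/10)$ that avoids $S\cup\frac12S$ and has $\dim K_i>s_d-1/i$. The set
$$
K=\{0\}\cup\bigcup_{i\geq1}K_i
$$
is compact and has diameter less than $r_0$. A difference $(z,h)$ of points from two different pieces satisfies $|h|>|z|$, so by (3) it is not in $S\cup\frac12S$.

Thus $K$ avoids $S\cup\frac12S$ and $\dim K\ge s_d$. Theorem 2(c), proved below, shows that $\dim K=s_d$. This gives Theorem 2(a).

## 3. A trigonometric inequality

From now on, $n\geq1$ is arbitrary, and the parameters $\alpha,\beta,\eta$ satisfy
$$
0<\alpha<1,\qquad \alpha+\beta=n/2,\qquad \eta:=\beta-\alpha>0.
$$
For $t\ge0$ define
$$
H(t)=\int_0^1\cos\Big(ts-\frac{\pi\alpha}2\Big)\,s^{\alpha-1}(1-s)^{\beta-1}\,ds .
$$

**Proposition 7.** In each of the following cases there is $c>0$ such that the stated inequality holds for all $t\ge0$.

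(i) If $n\le3$ and $\eta=2\varepsilon_{n+1}$, then $H(t)\ge c(1+t)^{-\alpha}$.

(ii) If $n\le3$ and $0<\eta\le0.001$, then $H(t)+2^\beta H(2t)\ge c(1+t)^{-\alpha}$.

(iii) If $n\ge4$, then $H(t)\ge c(1+t)^{-\alpha}$.

*Proof.* For $0\le t\le\pi/2$ the integrand is positive, so $H(t)>0$.

For $t>0$, $p>0$ and real $q$, put
$$
\varphi_{p,q}(t)=\frac1{\Gamma(p)}\int_0^\infty e^{-r}r^{p-1}(1-ir/t)^{-q}\,dr .
$$
In $\int_0^1e^{its}s^{\alpha-1}(1-s)^{\beta-1}ds$, deform the path to the two vertical rays $s=ir$ and $s=1+ir$, $r>0$. This gives
$$
H(t)=\Gamma(\alpha)t^{-\alpha}\operatorname{Re}\varphi_{\alpha,1-\beta}(t)
+\Gamma(\beta)t^{-\beta}\operatorname{Re}\Big(e^{i\theta}\,\overline{\varphi_{\beta,1-\alpha}(t)}\Big),
\qquad\theta=t-\frac{\pi(\alpha+\beta)}2. \tag{4}
$$
Formula (4) holds for any positive $\alpha$ and $\beta$.

As $t\to\infty$ we have $\varphi_{p,q}(t)\to1$. Since $\beta>\alpha$, it follows that $t^\alpha H(t)\to\Gamma(\alpha)$. By continuity, it suffices in each case to prove strict positivity of the left side.

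**A common estimate for (i) and (ii).** Assume $n\le3$, $\eta\le0.001$ and $t\ge\pi/2$. Then $\alpha<n/4<\beta<1$ and $\theta=t-\pi n/4$. Put
$$
p=\alpha,\qquad q=1-\beta,\qquad m=\frac n4\Big(1-\frac n4\Big),\qquad \varphi_{p,q}(t)=R+iI.
$$
Note that $p+q=1-\eta$ and $pq\le m\le\frac14$. Also $I\ge0$, because $(1-ir/t)^{-q}$ has argument in $(0,\pi/2)$.

Let $X_p$ and $Y_q$ be independent Gamma random variables of shapes $p$ and $q$ and unit scale. Since $\mathbb E\,e^{iuY_q}=(1-iu)^{-q}$, we have
$$
\varphi_{p,q}(t)=\mathbb E\exp(iX_pY_q/t).
$$
Using $|\sin u|\le|u|$ and $\cos u\ge1-u^2/2$, we obtain
$$
0\le I\le\frac mt,\qquad
R\ge1-\frac{p(p+1)q(q+1)}{2t^2}\ge1-\frac9{32t^2}\ge0.88. \tag{5}
$$

Adding independent Gamma variables of shape $\eta$ to $X_p$ and $Y_q$ raises their shapes to $\beta$ and $1-\alpha$, and increases their product. Hence
$$
|\varphi_{\beta,1-\alpha}(t)-\varphi_{p,q}(t)|\le\frac{(p+\eta)(q+\eta)-pq}t=\frac\eta t .
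$$
The function $\psi=\Gamma'/\Gamma$ is increasing, so
$$
\frac{\Gamma(\alpha)}{\Gamma(\beta)}\,t^\eta
\ge e^{\eta(\log t-\psi(\beta))}\ge1+\eta\,(\log t-\psi(\beta)).
$$
Write $h(t)=t^\beta H(t)/\Gamma(\beta)$. Inserting the last two estimates in (4) gives
$$
h(t)\ge\eta D(t)+R(1+\cos\theta)+I\sin\theta,
\qquad D(t):=R\,(\log t-\psi(\beta))-\frac1t . \tag{6}
$$
Since $-\psi(\beta)>-\psi(1)>0.57$ and $\log t>0.45$, we have $D(t)>0.88\cdot1.02-2/\pi>0$.

Let $t_0=\pi+\pi n/4$. If $\pi/2\le t\le t_0$, then $-\pi/4\le\theta\le\pi$. For $\theta\ge0$, the last two terms in the lower bound (6) are nonnegative. For $\theta<0$, their sum is at least $R-I>0$. Therefore
$$
H>0\quad\text{on }[0,t_0]. \tag{7}
$$

**Proof of (i).** Let $t\ge t_0$. Then $R\ge0.98$ by (5), and
$$
R(1+\cos\theta)+I\sin\theta\ge R-\sqrt{R^2+I^2}\ge-\frac{I^2}{2R}\ge-\frac{m^2}{1.96\,t_0^2}.
$$
Also $D(t)\ge D_0:=0.98\,(\log t_0-\psi(\beta))-1/t_0$.

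The classical values of $-\psi$ at $\frac14,\frac12,\frac34$ are $4.227\ldots$, $1.963\ldots$ and $1.085\ldots$. On $[\frac14,1]$ we have $0<\psi'<18$, and $\beta-n/4\le0.0003$. This gives the following bounds.

| $n$ | $\eta$ | $m$ | $t_0>$ | $-\psi(\beta)>$ | $D_0>$ | $\eta D_0>$ | $m^2/(1.96\,t_0^2)<$ |
|---|---|---|---|---|---|---|---|
| 1 | 0.0004 | 3/16 | 3.92 | 4.20 | 5 | 0.0020 | 0.0012 |
| 2 | 0.0006 | 1/4 | 4.71 | 1.95 | 3 | 0.0018 | 0.0015 |
| 3 | 0.0004 | 3/16 | 5.49 | 1.07 | 2.5 | 0.0010 | 0.0006 |

Comparing the last two columns shows that $h(t)>0$. With (7), this proves (i).

**Proof of (ii).** By (7) we may assume $t\ge t_0/2$, and we must show that $h(t)+h(2t)>0$. In this range $t>\pi/2$ and $m/t\le0.11$.

With $c=|\cos(\theta/2)|$ we have
$$
R(1+\cos\theta)+I\sin\theta\ge2Rc^2-2Ic\ge Rc^2-I^2/R.
$$
Let $\theta_1=t-\pi n/4$, $\theta_2=2t-\pi n/4$ and $c_j=|\cos(\theta_j/2)|$. Since $\pi n/8=\theta_2/2-\theta_1$,
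$$
\cos(3\pi/8)\le\cos(\pi n/8)\le c_2+|\sin\theta_1|\le c_2+2c_1 .
$$
By Cauchy–Schwarz, $c_1^2+c_2^2\ge\frac15\cos^2(3\pi/8)>0.029$. Now (5), (6) and $D>0$ give
$$
h(t)+h(2t)>0.88\cdot0.029-\frac{0.11^2+0.055^2}{0.88}>0 .
$$

**Proof of (iii).** Here $\beta>1$. Let
$$
J(u)=\int_0^u\cos(s-\pi\alpha/2)\,s^{\alpha-1}\,ds .
$$
This is positive for $0<u\le\pi/2$. For $u>\pi/2$, apply (4) with the pair $(\alpha,1)$ in place of $(\alpha,\beta)$. Since $\varphi_{\alpha,0}=1$, $|\varphi_{1,1-\alpha}|\le1$ and $\Gamma(\alpha)>1$, we get
$$
J(u)\ge\Gamma(\alpha)-u^{\alpha-1}>0.
$$
Finally, integration by parts gives, for $t>0$,
$$
H(t)=(\beta-1)\,t^{-\alpha}\int_0^1(1-s)^{\beta-2}J(ts)\,ds>0. \qquad ∎
$$

## 4. The upper bounds

We write
$$
\widehat\mu(\xi,\tau)=\int e^{-i(\xi\cdot x+\tau y)}\,d\mu(x,y),\qquad \rho=\rho(\xi,\tau)=|\xi|+|\tau|^{1/2}.
$$
The set $\{\rho\le R\}$ has volume proportional to $R^{n+2}$. Hence $\rho^{-2\alpha}$ is integrable near $0$ and is not integrable at infinity.

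### 4.1. The singular measure

Let $g(z)=\lambda|z|^2+O(|z|^3)$ be smooth near $0\in\mathbb R^n$, with $\lambda>0$. Fix a smooth $\omega\ge0$ supported in $\{\frac12\le|z|\le2\}$ such that $\sum_{r\in2^{\mathbb Z}}\omega(z/r)=1$ for $z\ne0$.

Let $r_1>0$ be small. For dyadic $r\le r_1$, let $\nu_r$ be the image of the measure $\omega(z/r)|z|^{-2\beta}dz$ under $z\mapsto(z,g(z))$. The measure
$$
\nu^g=\sum_{r\le r_1}\nu_r
$$
is finite, because $n-2\beta=2\alpha>0$. For all $r\in2^{\mathbb Z}$, define $\nu_r^0$ in the same way, with $\lambda|z|^2$ in place of $g$.

For $\tau\ne0$ put
$$
G_\lambda(\xi,\tau)=\frac{\pi^{n/2}}{\Gamma(\beta)}\,(\lambda|\tau|)^{-\alpha}\,H\Big(\frac{|\xi|^2}{4\lambda|\tau|}\Big).
$$

**Lemma 8.** If $r_1$ is small enough, the following hold for $\tau\ne0$.

(a) $\sum_{r\le r_1}|\widehat{\nu_r}|+\sum_r|\widehat{\nu^0_r}|\lesssim\rho^{-2\alpha}$.

(b) $\operatorname{Re}\sum_r\widehat{\nu_r^0}=G_\lambda$.

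(c) $\operatorname{Re}\widehat{\nu^g}=G_\lambda+o(\rho^{-2\alpha})$, uniformly as $\rho\to\infty$.

*Proof.* We use the standard stationary phase estimate [S, Chapter VIII]
$$
\Big|\int e^{-i(\xi\cdot w+\tau\phi(w))}a(w)\,dw\Big|\lesssim(1+|\xi|+|\tau|)^{-n/2}.
$$
It holds uniformly when $\phi$ and $a$ range over bounded subsets of $C^\infty$ on a ball, $a$ is supported in a fixed compact subset of that ball, and $|\det D^2\phi|$ is bounded below.

(a) Substitute $z=rw$. As $r\to0$, the functions $r^{-2}g(rw)$ converge to $\lambda|w|^2$ in $C^\infty$ on compact sets. So for $r\le r_1$,
$$
|\widehat{\nu_r}|\lesssim r^{2\alpha}(1+r|\xi|+r^2|\tau|)^{-n/2}\lesssim r^{2\alpha}(1+r\rho)^{-n/2}.
$$
Since $2\alpha-n/2=-\eta$, this gives
$$
|\widehat{\nu_r}|\lesssim\rho^{-2\alpha}\min\{(r\rho)^{2\alpha},(r\rho)^{-\eta}\}. \tag{8}
$$
The same bound holds for $\nu_r^0$, for every $r$. Summing over dyadic $r$ proves (a).

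(b) The bound (8) persists, uniformly in $\epsilon>0$, if the density of $\nu^0_r$ is multiplied by $e^{-\epsilon|z|^2}$. Indeed, the amplitudes $e^{-\epsilon r^2|w|^2}\omega(w)|w|^{-2\beta}$ are bounded in $C^\infty$. By dominated convergence,
$$
\sum_r\widehat{\nu^0_r}=\lim_{\epsilon\downarrow0}Z(\epsilon+i\lambda\tau),
\qquad Z(\zeta):=\int_{\mathbb R^n}|z|^{-2\beta}e^{-\zeta|z|^2-i\xi\cdot z}\,dz .
$$
For $\zeta>0$, insert $|z|^{-2\beta}=\Gamma(\beta)^{-1}\int_0^\infty v^{\beta-1}e^{-v|z|^2}dv$, evaluate the Gaussian integral, and substitute $s=\zeta/(v+\zeta)$. The result is
$$
Z(\zeta)=\frac{\pi^{n/2}}{\Gamma(\beta)}\,\zeta^{-\alpha}\int_0^1s^{\alpha-1}(1-s)^{\beta-1}e^{-s|\xi|^2/(4\zeta)}\,ds .
$$
By analytic continuation this holds for $\operatorname{Re}\zeta>0$. Let $\zeta\to i\lambda\tau$ and take real parts.

(c) Fix $L>1$, and compare $\sum_{r\le r_1}\widehat{\nu_r}$ with $\sum_r\widehat{\nu^0_r}$ for $\rho>L/r_1$. By (8), the terms with $r\rho\notin[1/L,L]$ contribute $O(L^{-2\alpha}+L^{-\eta})\,\rho^{-2\alpha}$ to each sum.

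The remaining measures have total mass $O(L^{2\alpha}\rho^{-2\alpha})$. On their supports, the phases $\tau g(z)$ and $\tau\lambda|z|^2$ differ by $O(|\tau|r^3)=O(L^3/\rho)$. Let $\rho\to\infty$ and then $L\to\infty$. ∎

### 4.2. Positivity forces a pattern

Call $E\subset\mathbb R^d$ *$\alpha$-positive* if there is a finite measure $\nu=\sum_j\nu_j$ such that each measure $\nu_j$ has compact support in $E\setminus\{0\}$ and, for some $c,C,\rho_0>0$ and almost every $(\xi,\tau)$,
$$
\sum_j|\widehat{\nu_j}|\le C\rho^{-2\alpha},\qquad\text{and}\qquad
\operatorname{Re}\widehat\nu\ge c\rho^{-2\alpha}\ \text{ if }\rho\ge\rho_0. \tag{9}
$$

**Lemma 9.** In cases (i) and (iii) of Proposition 7, $S$ is $\alpha$-positive. In case (ii), $S\cup\frac12S$ is $\alpha$-positive.

*Proof.* Let $g_1$ and $g_2$ be the functions whose graphs are $S$ and $\frac12S$ near $0$. They correspond to $\lambda=1$ and $\lambda=2$.

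In cases (i) and (iii) we have $G_1\gtrsim(|\tau|+|\xi|^2)^{-\alpha}\gtrsim\rho^{-2\alpha}$. By Lemma 8, $\nu=\nu^{g_1}$ satisfies (9).

In case (ii), put $t=|\xi|^2/(8|\tau|)$. Then
$$
2^\alpha G_2+2^\beta G_1=\frac{\pi^{n/2}}{\Gamma(\beta)}\,|\tau|^{-\alpha}\big(H(t)+2^\beta H(2t)\big)\gtrsim\rho^{-2\alpha}.
$$
By Lemma 8, $\nu=2^\alpha\nu^{g_2}+2^\beta\nu^{g_1}$ satisfies (9). ∎

Let $B_\Pi(p,r)$ denote a ball in the parabolic metric on $\mathbb R^n\times\mathbb R$.

**Lemma 10.** Let $E$ be $\alpha$-positive and let $s>n+2-2\alpha$. Suppose that a compact set $K$ supports a probability measure $\mu$ with $\mu(B_\Pi(p,r))\lesssim r^s$ for all $p$ and all $r\le1$. Then $K$ does not avoid $E$.

*Proof.* Fix a smooth, compactly supported $\Phi\ge0$ such that $\widehat\Phi\ge0$ everywhere and $\widehat\Phi\ge1$ on $\{\rho\le1\}$. A suitable multiple of the autocorrelation of a small bump function will do. Put $\Phi_R(x,y)=R^{n+2}\Phi(Rx,R^2y)$. For $R\ge1$,
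$$
\int_{\rho\le R}|\widehat\mu|^2\le(2\pi)^d\iint\Phi_R(p-q)\,d\mu(p)\,d\mu(q)\lesssim R^{n+2-s}.
$$
Summing over dyadic $R$ gives
$$
\int|\widehat\mu|^2\rho^{-2\alpha}<\infty. \tag{10}
$$

Suppose that $K$ avoids $E$. For each $j$, the symmetric compact set $K-K$ is at positive distance from the support of $\nu_j$. Let $\tilde\mu$ be the reflection of $\mu$ in the origin. For large $R$,
$$
\int|\widehat\mu|^2\,\widehat{\nu_j}\,\widehat{\Phi_R}=(2\pi)^d\,(\mu*\tilde\mu*\nu_j*\Phi_R)(0)=0 .
$$
Let $R\to\infty$, so that $\widehat{\Phi_R}\to\widehat\Phi(0)>0$ boundedly, and then sum over $j$. Both steps are justified by (9), (10) and dominated convergence. We obtain
$$
\int|\widehat\mu|^2\operatorname{Re}\widehat\nu=0 .
$$
By (9) and $|\widehat\mu|\le1$, it follows that
$$
c\int_{\rho\ge\rho_0}|\widehat\mu|^2\rho^{-2\alpha}\le\nu(\mathbb R^d)\,\operatorname{vol}\{\rho<\rho_0\}. \tag{11}
$$

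The right side of (11) does not depend on $\mu$. Fix $p_0$ in the support of $\mu$, and let $\mu_\delta$ be the normalized restriction of $\mu$ to $B(p_0,\delta)$. Each $\mu_\delta$ satisfies the hypothesis of the lemma, with its own implicit constant, and hence satisfies (11).

As $\delta\to0$, we have $|\widehat{\mu_\delta}|\to1$ pointwise. Fatou's lemma then gives $\int_{\rho\ge\rho_0}\rho^{-2\alpha}<\infty$, which is false. ∎

### 4.3. Proof of Theorem 2(b) and (c)

Let $E$ be $\alpha$-positive, and let $K$ be Borel with $\dim K>d-\alpha$. By Frostman's lemma [M, Theorem 8.8], some compact subset of $K$ supports a probability measure $\mu$ with $\mu(B(p,r))\lesssim r^\sigma$, where $\sigma>d-\alpha$.

A parabolic ball of radius $r\le1$ is covered by $O(r^{-n})$ Euclidean balls of radius $r^2$. Hence
$$
\mu(B_\Pi(p,r))\lesssim r^{2\sigma-n},\qquad\text{and}\qquad 2\sigma-n>n+2-2\alpha .
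$$
By Lemma 10, $K$ does not avoid $E$. So every Borel set avoiding $E$ has dimension at most $d-\alpha$.

Now apply Lemma 9.

- If $n\le3$, then $\alpha=n/4-\eta/2$, so $d-\alpha=s_d+\eta/2$. Case (i) gives part (b). Case (ii), with $\eta\to0$, gives part (c).
- If $n\ge4$, case (iii) with $\alpha\to1$ gives the bound $d-1=s_d$ for sets avoiding $S$. This proves both parts.

This completes the proof of Theorem 2. Theorem 1 is the case $S=\{(z,z^2):z\in\mathbb R\}$, for which $\frac12S=\{(z,2z^2):z\in\mathbb R\}$. ∎

## 5. Proof of Theorem 3, and the remaining gap

In the proof of Theorem 3 we take $n=1$ and $\eta=0.0004$, so that $2\alpha=0.4996$.

**Part (a).** For compact planar sets, $\dim_\Pi K\ge2\dim K-1$, by the covering argument in Section 4.3. So the set in Theorem 1(a) has parabolic dimension at least $5/2$.

Conversely, suppose that $K$ is compact and $\dim_\Pi K>3-2\alpha=2.5004$. The parabolic Frostman lemma [KOS, Lemma 2] provides a probability measure on $K$ with $\mu(B_\Pi(p,r))\lesssim r^s$ for some $s>3-2\alpha$. By Lemmas 9 and 10, $K$ does not avoid the parabola.

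**Part (b), upper bound.** Let $A$ be as in the definition of $\mathfrak m(\delta)$, and write $|A|$ for its area. The function $Q(p)=|A\cap(A+p)|$ is continuous and at most $|A|$. It vanishes at $(z,z^2)$ whenever $|z|\ge\delta$.

Apply Fourier inversion to each integral $\int Q\,d\nu^0_r$, with $\lambda=1$, and sum over $r$ using Lemma 8(a) and (b). This gives
$$
\int_{\mathbb R}Q(z,z^2)\,|z|^{-2\beta}\,dz=(2\pi)^{-2}\int|\widehat{1_A}|^2\,G_1 .
$$
The left side is $O(|A|\,\delta^{2\alpha})$.

On the right side, $G_1\gtrsim\rho^{-2\alpha}$ by Proposition 7(i). Also $|\widehat{1_A}|\ge|A|/2$ on a fixed neighbourhood of $0$. So the right side is $\gtrsim|A|^2$, and hence $|A|\lesssim\delta^{0.4996}$.

**Part (b), lower bound.** Let $A_m$ be the union of the level-$m$ boxes of Section 2.2. By Lemma 5 these boxes are disjoint, and two points of $A_m$ differing by $(z,z^2)$ lie in the same box. This forces $|z|\le N^{-m}$.

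Fix $k$ and then $N$ large in terms of $\epsilon$. By (1),
$$
|A_m|=\big(|U||V|N^{-3}\big)^m\ge N^{-m(1/2+\epsilon)}.
$$
Taking the least $m$ with $N^{-m}<\delta$ gives $\mathfrak m(\delta)\ge c_\epsilon\delta^{1/2+\epsilon}$. ∎

**The remaining gap.** At the critical exponent in the plane, $\alpha=\beta=\frac14$, the function $H$ is a positive constant multiple of
$$
t^{1/4}J_{-1/4}(t/2)\,\cos(t/2-\pi/8),
$$
where $J_{-1/4}$ is the Bessel function. The zeros of the last two factors agree asymptotically but not exactly. The first ones are at $t\approx4.01$ and $t=5\pi/4\approx3.93$, and $H$ is slightly negative between them. This is why Proposition 7(i) needs a fixed $\eta>0$. In (ii), the second parabola compensates on these short intervals.

I expect that the threshold for the single parabola is exactly $7/4$, but the argument above does not prove it.
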